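\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[textwidth=15cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\br}{\mathbf{r}}

\begin{document}

\title[On fewnomials]{On fewnomials: a short proof of the theorem of
  Fuchs, Mantova and Zannier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Extending work on a conjecture of Erd\H{o}s and R\'enyi, Fuchs,
  Mantova and Zannier proved that if $f(x,y)$ is monic of degree $d$
  in $y$ and has $l$ terms in $x$, then the number of terms of a
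  polynomial solution of $f(x,g(x))=0$ is bounded in terms of $d$ and
  $l$. Their proof combines resolution of singularities, multivariate
  expansions and Diophantine approximation over function fields.

  We give a short proof in which these three tools are replaced by
  Dirichlet's box principle and one count of dimensions. It also
  yields the explicit bound $(2dl)^{(26l)^l}$, which is polynomial in
  $d$ for fixed $l$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{fewnomial} is a polynomial of which we control the number of
non-zero terms, but neither the exponents nor the coefficients. Sums
and products of fewnomials are plainly fewnomials. It is much less
clear that the property survives when one solves an algebraic
equation, because many terms may cancel.

The first question of this kind is due to \textsc{P.\ Erd\H{o}s} and
\textsc{A.\ R\'enyi}, who asked whether a bound for the number of
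terms of $g(x)^2$ implies one for $g(x)$ \cite{Erdos}.
\textsc{A.\ Schinzel} \cite{Schinzel} answered this affirmatively, for
all powers of $g$. \textsc{U.\ Zannier} \cite{Zannier} then treated
arbitrary compositions $p(g(x))$, by an argument which
\textsc{C.\ Karolus} \cite{Karolus} later made explicit. Finally,
\textsc{C.\ Fuchs}, \textsc{V.\ Mantova} and Zannier \cite{FMZ}
settled the case of a general monic equation. Our aim is to give a
simpler proof of their theorem.

\subsection{Main results}

For integers $d,l\ge1$ put
\[
  B(d,l):=(2dl)^{(26l)^l}.
\]
Apart from the explicit bounds, the following statements are Theorems
1.1, 1.2 and 2.2 of \cite{FMZ}.

\begin{thm}\label{thm:simple}
  Suppose that $f\in\C[x,y]$ is monic of degree $d$ in $y$ and
  involves at most $l$ distinct powers of $x$. Then every $g\in\C[x]$
  with $f(x,g(x))=0$ has at most $B(d,l)$ terms.
\end{thm}

As in \cite{FMZ}, it is convenient to regard the powers of $x$ as
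values of independent variables.

\begin{thm}\label{thm:poly}
  Suppose that $f\in\C[t_1,\dots,t_l,y]$ is monic in $y$ and has
  degree at most $d$ in each variable, and let $n_1,\dots,n_l\ge0$ be
  integers. Then every $g\in\C[x]$ with
  $f(x^{n_1},\dots,x^{n_l},g(x))=0$ has at most $B(d,l)$ terms.
\end{thm}

The polynomial $(x^n-1)/(x-1)$ shows that the conclusion has to change
when $f$ is not monic.

\begin{thm}\label{thm:rational}
  Suppose that $f\in\C[t_1,\dots,t_l,y]$ has degree at most $d$ in
  each variable, and let $n_1,\dots,n_l$ be integers such that
  $f(x^{n_1},\dots,x^{n_l},y)\neq0$. Then every $g\in\C(x)$ with
  $f(x^{n_1},\dots,x^{n_l},g(x))=0$ is a quotient of two polynomials,
  possibly not coprime, with at most $B(d^2,l)$ terms each.
\end{thm}

For the applications to integral points, to composite rational
functions and to a toric Bertini theorem we refer to \cite{FMZ}. A
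weaker form of the last of these, valid in every characteristic, is
proved by other means in \cite{Gandini}.

\subsection{Proof methods and quantitative issues}

The proof in \cite{FMZ} resolves singularities in order to expand $g$
in a multivariate series. (An earlier version constructed multivariate
Puiseux-type series instead.) It then estimates the heights of the
coefficients and the genus of the field they generate, applies an
$S$-unit inequality, and runs a double induction over $l$ and over the
relative sizes of the $n_i$. This gives the statement for rational
functions, and a further argument leads to polynomials.

Here we find by linear algebra a differential equation for the root of
$f$, and this removes one variable. There is a single induction, on
$l$, and it treats polynomials directly. Besides basic algebra we use
only the four textbook facts listed in \S\ref{sub:lemmas}.

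Several ingredients are borrowed. The induction on $l$, the elementary
Lemma~\ref{lem:relation} and the passage to non-monic equations follow
\cite[\S2]{FMZ}. The use of Dirichlet's theorem to introduce an
auxiliary variable goes back to Schinzel \cite{Schinzel}; see also
\cite{SZ}. Producing differential equations by counting dimensions is
a standard device, found for instance in \cite{Lipshitz} and, for
algebraic functions, in \cite{Bostan}. Differentiation along a curve
in a torus is used for related problems in \cite{CZ}. The step which
we believe to be new is in Proposition~\ref{prop:L}: the count leaves
enough room to force gaps in the relation, and since $g$ is a
polynomial, the relation breaks apart at the gaps.

The bounds of \cite{FMZ} are effective but are not computed there;
they are described as highly iterated exponentials. Ours is doubly
exponential in $l\log l$, and we have not optimized it. For pure
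powers the singly exponential bound of \cite{SZ} remains better.

\section{Variations and reductions}

\subsection{A variation with rational exponents}

We work in
\[
  R:=\bigcup_{N\ge1}\C[x^{\pm1/N}],\qquad
  K:=\bigcup_{N\ge1}\C(x^{1/N}).
\]
The \emph{exponents} of an element of $R$ are those of its non-zero
terms. The derivation $\theta:=x\,\frac{d}{dx}$ of $K$ has field of
constants $\C$. It maps $R$ to itself and creates no new exponents.

A Laurent polynomial has \emph{degree at most $d$} in a variable if
all the exponents of that variable lie in $[-d,d]$. For $\bn\in\Q^l$
we write $x^{\bn}=(x^{n_1},\dots,x^{n_l})$. Given $d\ge1$ and $l\ge0$,
we call $g\in K$ a \emph{$(d,l)$-root} if
\[
  f(x^{\bn},g)=0
\]
for some $\bn\in\Q^l$ and some $f\in\C[t_1^{\pm1},\dots,t_l^{\pm1},y]$
which is monic in $y$ and of degree at most $d$ in each variable. Such
a $g$ lies in $R$, because each ring $\C[x^{\pm1/N}]$ is integrally
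closed.

Let $T(d,l)\le\infty$ be the supremum of the numbers of terms of all
$(d,l)$-roots. It is non-decreasing in $d$, and $T(d,0)=1$. We shall
prove the following, which contains Theorem~\ref{thm:poly}.

\begin{thm}\label{thm:T}
  For all $d,l\ge1$ we have $T(d,l)\le B(d,l)$.
\end{thm}

\subsection{Classical facts and a lemma}\label{sub:lemmas}

\begin{enumerate}
\item[(F1)] (Dirichlet.) Given real numbers $\alpha_1,\dots,\alpha_m$
  and an integer $Q\ge2$, there are integers $q,q_1,\dots,q_m$ with
  $1\le q\le Q^m$ and $|q\alpha_i-q_i|\le1/Q$ for all $i$.
\item[(F2)] In a differential field, the kernel of a non-zero linear
  differential operator of order at most $J$ has dimension at most $J$
  over the constants.
\item[(F3)] (Newton--Puiseux.) If $\Omega$ is an algebraically closed
  field of characteristic zero, then so is
  $\bigcup_{N\ge1}\Omega((u^{1/N}))$.
\item[(F4)] A homomorphism from a commutative ring to an algebraically
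  closed field extends to every integral extension of that ring.
\end{enumerate}

A small linear relation among the $n_i$ saves one variable.

\begin{lem}\label{lem:relation}
  Let $g$ be a $(d,l)$-root, with $f$ and $\bn$ as above. If
  $h_1n_1+\dots+h_ln_l=0$ for integers $h_i$, not all zero, with
  $|h_i|\le H$, then $g$ is a $(2dH,l-1)$-root.
\end{lem}

\begin{proof}
  Say $h_l\ne0$. The Laurent polynomial
  $f(t_1^{h_l},\dots,t_{l-1}^{h_l},t_1^{-h_1}\cdots
  t_{l-1}^{-h_{l-1}},y)$ is monic in $y$, has degree at most $2dH$ in
  each variable, and vanishes at $t_i=x^{n_i/h_l}$, $y=g$.
\end{proof}

\section{Introduction to the proof}

We sketch the idea in the case of a square root. Nothing in this
section is used later, and the implied constants depend only on $l$.

Dirichlet's theorem lets us rewrite the equation as
$g^2=\Phi(x^{r_1},\dots,x^{r_{l-1}},x)$ with $|r_i|\le\varepsilon$.
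Here $\Phi(\bt,u)$ has degree $O(1)$ in each $t_i$, while its degree
$b$ in $u$ is bounded only in terms of $\varepsilon$ and $l$. Put
$z=\sqrt{\Phi}$, and let $D$ be the derivation in $\bt,u$ which lifts
$\theta$. Consider the products
\[
  \bt^{\lambda}u^{\mu}D^jz,\qquad
  j\le J,\quad|\lambda_i|\le J,\quad|\mu|\le Jb .
\]
There are about $bJ^{l+1}$ of them, but they span a space of dimension
$O(bJ^l)$. So they remain linearly dependent if we keep only the $\mu$
divisible by a suitable integer $s$, of the order of $J$.

Now put $t_i=x^{r_i}$, $u=x$, $z=g$ in such a relation. The
coefficient of each $u^\mu$ becomes an element of $R$ with exponents
$O(b+\varepsilon J)$. These are smaller than $s/2$ if we first fix
$\varepsilon$ small, and then take $J$ to be a large multiple of $b$.
Different values of $\mu$ then cannot interact, and we obtain a
differential equation for $z$ \emph{whose coefficients do not involve
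$u$}. This forces $z$ to be a sum of at most $J$ powers of $u$ with
coefficients algebraic over $\C(\bt)$, and induction applies. The
argument can fail only if the substitution kills a non-zero function
of bounded degree, and that case is covered by
Lemma~\ref{lem:relation}.

\section{Reduction to small exponents}

Fix $d,l\ge1$. From now on $\bt=(t_1,\dots,t_{l-1})$,
$A_0:=\C[t_1^{\pm1},\dots,t_{l-1}^{\pm1},u^{\pm1}]$, and
\begin{equation}\label{eq:constants}
  Q:=24d^3l^2,\qquad b:=Q^l,\qquad s:=8b,\qquad J:=3ds,\qquad k:=2dJ.
\end{equation}

\begin{prop}\label{prop:small}
  Let $g$ be a $(d,l)$-root. After a substitution $x\mapsto x^\gamma$
  with $\gamma\in\Q^*$, which preserves the number of terms, the
  following hold.
  \begin{enumerate}
  \item[(a)] We have $F(x^{\br},x,g)=0$, where $\br\in\Q^{l-1}$
    satisfies $|r_i|\le1/Q$, and $F\in A_0[y]$ is monic, irreducible,
    of degree at most $d$ in $y$ and in each $t_i$, and of degree at
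    most $b$ in $u$.
  \item[(b)] The exponents of $g$ lie in $[-2b,2b]$.
  \end{enumerate}
\end{prop}

\begin{proof}
  (a) Let $f(x^{\bn},g)=0$ as in the definition. We claim that we may
  assume
  \[
    n_l=q,\qquad n_i=q_i+r_i\quad(i<l),
  \]
  with integers $|q_i|\le q\le Q^{l-1}$ and with $|r_i|\le1/Q$. This
  is clear if $\bn=0$. Otherwise, reorder the variables so that
  $|n_l|$ is maximal, apply (F1) to the numbers $n_i/n_l$ for $i<l$,
  and take $\gamma=q/n_l$.

  The monic polynomial
  $f(t_1u^{q_1},\dots,t_{l-1}u^{q_{l-1}},u^q,y)$ vanishes at
  $(x^{\br},x,g)$. It satisfies the required degree bounds, as
  $dlq\le b$. Since $A_0$ is factorial, it has a monic irreducible
  factor $F\in A_0[y]$ vanishing at the same point. The largest
  exponent of a given variable is additive in products, and is
  non-negative for polynomials monic in $y$. Likewise the smallest
  exponent is additive and non-positive. Hence $F$ inherits the degree
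  bounds.

  (b) The coefficients of $F(x^{\br},x,y)$ have exponents of absolute
  value at most $b+(l-1)d/Q\le2b$. Let $e=\deg_yF$. If the largest
  exponent $\rho$ of $g$ exceeded $2b$, the term of $g^e$ with
  exponent $e\rho>2b+(e-1)\rho$ could not cancel. The smallest
  exponent is treated in the same way.
\end{proof}

\section{From a dimension count to differential equations}
\label{sec:count}

Let $g$, $\br$ and $F=y^e+\sum_{i<e}c_iy^i$ be as in
Proposition~\ref{prop:small}. The ring $A:=A_0[y]/(F)$ is a domain. If
$z$ denotes the class of $y$, then $1,z,\dots,z^{e-1}$ is a basis of
$A$ over $A_0$, and $\Delta:=F_y(\bt,u,z)$ is not zero. We have a
homomorphism of $\C$-algebras
\[
  \phi:A\to R,\qquad t_i\mapsto x^{r_i},\quad u\mapsto x,\quad
  z\mapsto g .
\]
The commuting derivations
\[
  \partial:=u\frac{\partial}{\partial u},\qquad
  D:=u\frac{\partial}{\partial u}
  +\sum_{i<l}r_it_i\frac{\partial}{\partial t_i}
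\]
of $\C(\bt,u)$ extend uniquely to the fraction field of $A$, where
they still commute. Each $\delta\in\{\partial,D\}$ multiplies every
monomial in $\bt,u$ by a constant, and satisfies
\begin{equation}\label{eq:dz}
  \Delta\,\delta z=-\sum_{i<e}\delta(c_i)z^i .
\end{equation}
In particular, both derivations preserve the ring $A':=A[1/\Delta]$.

\subsection{Degrees}

For an integer $p\ge0$, let $\M_p$ be the set of monomials
$\bt^\lambda u^\mu\in A_0$ with $|\lambda_i|\le pd$ for all $i$ and
$|\mu|\le pb$. Writing $\langle\,\cdot\,\rangle$ for the $\C$-linear
span, we have $c_i\in\langle\M_1\rangle$. Put
\[
  V_p:=\sum_{j=0}^{p}\langle\M_{p-j}\rangle z^j\subseteq A .
\]
These spaces increase with $p$, and $V_pV_{p'}\subseteq V_{p+p'}$.

\begin{lem}\label{lem:degrees}
  \leavevmode
  \begin{enumerate}
  \item[(a)] $V_p\subseteq\sum_{j<e}\langle\M_p\rangle z^j$. In
    particular, $\dim V_p\le d\cdot\#\M_p$.
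  \item[(b)] $\Delta^{2J}\delta^jz\in V_k$ for
    $\delta\in\{\partial,D\}$ and $0\le j\le J$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (a) For $e\le j\le p$, the equation $z^e=-\sum_{i<e}c_iz^i$ gives
  $\langle\M_{p-j}\rangle z^j\subseteq\sum_{i<j}\langle\M_{p-i}\rangle
  z^i$. So the summands with $j\ge e$ may be omitted from the
  definition of $V_p$.

  (b) We have $\Delta\in V_{d-1}$, and $\Delta\,\delta z\in V_d$ by
  \eqref{eq:dz}. The Leibniz rule then gives
  $\Delta\,\delta(V_p)\subseteq V_{p+d-1}$. The elements
  $w_j:=\Delta^{2j}\delta^jz$ satisfy $w_0=z\in V_1$ and
  \[
    w_{j+1}=\Delta\cdot(\Delta\,\delta w_j)
    -2j\,(\Delta\,\delta\Delta)\,w_j ,
  \]
  so $w_j\in V_{1+2j(d-1)}$ by induction. Hence
  $\Delta^{2J-2j}w_j\in V_{1+2J(d-1)}\subseteq V_k$.
\end{proof}

The count will take place in the space $V:=V_{(l+1)k}$.

\begin{lem}\label{lem:degenerate}
  If $\phi$ is not injective on $V$, then $g$ is a $(b^5,l-1)$-root.
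\end{lem}

\begin{proof}
  Let $0\neq w\in V$ with $\phi(w)=0$, and let $\nu\in A_0$ be the
  determinant of multiplication by $w$ in the basis
  $1,\dots,z^{e-1}$. Then $\nu\ne0$ because $A$ is a domain, and
  $\nu\in wA$ by the Cayley--Hamilton theorem, so $\phi(\nu)=0$. Since
  $wz^j\in V_{3lk}$ for $j<e$, Lemma~\ref{lem:degrees}(a) gives
  $\nu\in\langle\M_{3dlk}\rangle$.

  Two distinct monomials of $\M_{3dlk}$ must therefore have the same
  image under $\phi$. This is a non-trivial linear relation among
  $r_1,\dots,r_{l-1},1$, with integer coefficients of absolute value
  at most $H:=6dlkb=288d^3lb^2\le12Qb^2$. Apply
  Lemma~\ref{lem:relation} to $F$, which has degree at most $b$ in
  each variable, and note that $2bH\le24Qb^3\le b^5$.
\end{proof}

\subsection{The injective case}

\emph{For the rest of this section we assume that $\phi$ is injective
on $V$.} Then $\phi(\Delta)\ne0$, so $\phi$ extends to a homomorphism
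$A'\to K$. Moreover
\begin{equation}\label{eq:commute}
  \phi\circ D=\theta\circ\phi\quad\text{on }A'.
\end{equation}
Indeed, it suffices to check this on $t_i$, $u$ and $z$. For $t_i$ and
$u$ it is clear. For $z$, apply $\theta$ to $F(x^{\br},x,g)=0$ and
compare with \eqref{eq:dz}.

\begin{prop}\label{prop:L}
  There is an operator $L=\sum_{j=0}^{J}a_j(\bt)D^j$ with $Lz=0$,
  where the $a_j$ are Laurent polynomials in $\bt$ alone, lie in $V$,
  and are not all zero.
\end{prop}

\begin{proof}
  By Lemma~\ref{lem:degrees}(b), the space $V$ contains the elements
  \[
    \bt^\lambda u^\mu\Delta^{2J}D^jz,\qquad
    \bt^\lambda u^\mu\in\M_{lk},\quad s\mid\mu,\quad0\le j\le J .
  \]
  Since $s$ divides $k$, at least a fraction $1/s$ of the monomials of
  $\M_{lk}$ have $s\mid\mu$. So this family has more than
  $(J/s)\cdot\#\M_{lk}=3d\cdot\#\M_{lk}$ members. On the other hand,
  $\#\M_p=(2pd+1)^{l-1}(2pb+1)$, whence
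  \[
    \dim V\le d\cdot\#\M_{(l+1)k}\le d\,(1+1/l)^l\cdot\#\M_{lk}
    <3d\cdot\#\M_{lk}.
  \]
  The family is thus linearly dependent over $\C$. Dividing a relation
  by $\Delta^{2J}$, we obtain
  \begin{equation}\label{eq:relation}
    \sum_{\mu\in s\Z}u^\mu L_\mu z=0,\qquad
    L_\mu=\sum_{j=0}^{J}a_{\mu j}(\bt)D^j,
  \end{equation}
  where the $a_{\mu j}$ are not all zero and have degree at most $lkd$
  in each $t_i$.

  By \eqref{eq:commute}, we have
  $\phi(L_\mu z)=\sum_ja_{\mu j}(x^{\br})\,\theta^jg$. This is an
  element of $R$, and by Proposition~\ref{prop:small} its exponents
  have absolute value at most
  \[
    2b+\frac{(l-1)\,lkd}{Q}<\frac s4+\frac{6d^3l^2s}{Q}=\frac s2 .
  \]
  Hence no two of the elements $x^\mu\phi(L_\mu z)$, $\mu\in s\Z$,
  have an exponent in common. Their sum is zero by
  \eqref{eq:relation}, so each of them is zero. As
  $\Delta^{2J}L_\mu z\in V$, injectivity gives $L_\mu z=0$ for every
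  $\mu$. Take for $L$ any $L_\mu$ with a non-zero coefficient.
\end{proof}

\begin{prop}\label{prop:P}
  There is a non-zero $P\in\C[X]$ of degree at most $J$ with
  $P(\partial)z=0$.
\end{prop}

\begin{proof}
  The coefficients of $L$ do not involve $u$, so $\partial$ commutes
  with $L$, and $L\partial^iz=0$ for all $i$. By \eqref{eq:commute},
  the $J+1$ elements $\phi(\partial^iz)\in K$, $0\le i\le J$, are
  killed by $\sum_ja_j(x^{\br})\theta^j$. This operator is non-zero by
  injectivity. By (F2) these elements are linearly dependent over
  $\C$, that is, $\phi(P(\partial)z)=0$ for some $P\ne0$ of degree at
  most $J$. Since $\Delta^{2J}P(\partial)z\in V$ by
  Lemma~\ref{lem:degrees}(b), injectivity gives $P(\partial)z=0$.
\end{proof}

\begin{prop}\label{prop:terms}
  The number of terms of $g$ is at most $J^2\,T(d,l-1)$.
\end{prop}

\begin{proof}
  Let $\Omega$ be an algebraic closure of $\C(\bt)$. By (F3), the
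  fraction field of $A$ embeds over $\C(\bt,u)$ into $\Omega((v))$,
  where $v^N=u$ for some $N\ge1$. Write $z=\sum_jz_jv^j$ with
  $z_j\in\Omega$. By uniqueness of the extension, $\partial$ acts
  termwise, multiplying $z_jv^j$ by $j/N$. Proposition~\ref{prop:P}
  thus says that $P(j/N)z_j=0$ for all $j$. Therefore
  \[
    z=\sum_{j\in\Sigma}z_jv^j,\qquad\#\Sigma\le J .
  \]
  By Lagrange interpolation, each $z_jv^j$ is obtained from $z$ by
  applying a polynomial in $\partial$, so it lies in $A'$. As $v$ is a
  unit of $A'[v]$, we get $z_j\in A'[v]$.

  By (F4), $\phi$ extends to a homomorphism from $A'[v]$ to an
  algebraic closure of $K$. From $\phi(v)^N=x$ we see that $\phi(v)$
  is a constant multiple of $x^{1/N}$, so the extension still takes
  values in $K$. With $g_j:=\phi(z_j)\in K$ we have
  \begin{equation}\label{eq:g}
    g=\sum_{j\in\Sigma}g_j\,\phi(v)^j .
  \end{equation}

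  Now $F(\bt,v^N,\sum_jz_jv^j)=0$ is an identity in
  $\Omega[v^{\pm1}]$, so we may replace $v$ in it by any $\xi\in\C^*$.
  Applying $\phi$ afterwards, we find
  \[
    F\Bigl(x^{\br},\,\xi^N,\sum_{j\in\Sigma}g_j\xi^j\Bigr)=0 .
  \]
  Since $F(\bt,\xi^N,y)$ is monic in $y$ and of degree at most $d$ in
  each variable, $\sum_jg_j\xi^j$ is a $(d,l-1)$-root for every
  $\xi\in\C^*$. Take $\xi=2^i$ for $0\le i<\#\Sigma$. The Vandermonde
  matrix $(2^{ij})$ is invertible, so each $g_j$ is a $\C$-linear
  combination of at most $J$ such roots. Thus $g_j$ lies in $R$ and
  has at most $J\,T(d,l-1)$ terms, and \eqref{eq:g} concludes the
  proof.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorems \ref{thm:T} and \ref{thm:poly}]
  Given a $(d,l)$-root, apply Proposition~\ref{prop:small}. Then use
  Proposition~\ref{prop:terms} if $\phi$ is injective on $V$, and
  Lemma~\ref{lem:degenerate} if it is not. Since $J=24db\le b^2$, we
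  obtain
  \begin{equation}\label{eq:recursion}
    T(d,l)\le\max\bigl\{b^4\,T(d,l-1),\ T(b^5,l-1)\bigr\},\qquad
    b=(24d^3l^2)^l .
  \end{equation}
  As $T(d,0)=1$ for all $d$, it follows by induction on $l$ that
  $T(d,l)$ is finite.

  For the explicit bound, put $Y=2dl$ and $E=(26l)^{l-1}$, and note
  that $b\le Y^{5l}$. We have $T(a,l-1)\le(2al)^E$ for all $a\ge1$:
  this is trivial if $l=1$, and follows from the inductive hypothesis
  if $l>1$. The two quantities on the right of \eqref{eq:recursion}
  are therefore at most $Y^{20l+E}$ and $Y^{(25l+1)E}$. Both are at
  most $Y^{26lE}=B(d,l)$.
\end{proof}

\section{Proofs of the remaining assertions}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
  Write $f=y^d+\sum_{i=1}^lx^{n_i}p_i(y)$ with $\deg p_i<d$, and apply
  Theorem~\ref{thm:poly} to $y^d+\sum_{i=1}^lt_ip_i(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
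  Write $f=\sum_if_i(t_1,\dots,t_l)y^i$, and let $e$ be the largest
  index with $f_e(x^{\bn})\ne0$. Then $e\ge1$, since $g$ is a root.
  The polynomial
  \[
    y^e+\sum_{i<e}f_if_e^{\,e-1-i}y^i
  \]
  has degree at most $d^2$ in each variable, and vanishes at
  $t_i=x^{n_i}$, $y=f_e(x^{\bn})g$. So the rational function
  $f_e(x^{\bn})g$ is integral over $\C[x^{\pm1}]$, hence belongs to
  this ring, and it has at most $B(d^2,l)$ terms by
  Theorem~\ref{thm:T}. The denominator $f_e(x^{\bn})$ has at most
  $(d+1)^l\le B(d^2,l)$ terms. Multiplying both by a power of $x$
  gives the required polynomials.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bostan} A.~Bostan, F.~Chyzak, G.~Lecerf, B.~Salvy and
  \'E.~Schost, \emph{Differential equations for algebraic functions},
  Proceedings of ISSAC 2007, ACM, 2007, 25--32.

\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{Some cases of Vojta's
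    conjecture on integral points over function fields}, J. Algebraic
  Geom. \textbf{17} (2008), 295--333.

\bibitem{Erdos} P.~Erd\H{o}s, \emph{On the number of terms of the
    square of a polynomial}, Nieuw Arch. Wiskunde (2) \textbf{23}
  (1949), 63--65.

\bibitem{FMZ} C.~Fuchs, V.~Mantova and U.~Zannier, \emph{On
    fewnomials, integral points, and a toric version of Bertini's
    theorem}, J. Amer. Math. Soc. \textbf{31} (2018), 107--134;
  earlier version arXiv:1412.4548v1.

\bibitem{Gandini} F.~Gandini, M.~Hering, D.~Maclagan, F.~Mohammadi,
  J.~Rajchgot, A.~K.~Wheeler and J.~Yu, \emph{Toric and tropical
    Bertini theorems in positive characteristic}, arXiv:2111.13214.

\bibitem{Karolus} C.~Karolus, \emph{Explicit bounds for composite
    lacunary polynomials}, arXiv:1704.04292.

\bibitem{Lipshitz} L.~Lipshitz, \emph{The diagonal of a $D$-finite
    power series is $D$-finite}, J. Algebra \textbf{113} (1988),
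  373--378.

\bibitem{Schinzel} A.~Schinzel, \emph{On the number of terms of a
    power of a polynomial}, Acta Arith. \textbf{49} (1987), 55--70.

\bibitem{SZ} A.~Schinzel and U.~Zannier, \emph{On the number of terms
    of a power of a polynomial}, Rend. Lincei Mat. Appl. \textbf{20}
  (2009), 95--98.

\bibitem{Zannier} U.~Zannier, \emph{On composite lacunary polynomials
    and the proof of a conjecture of Schinzel}, Invent. Math.
  \textbf{174} (2008), 127--138.

\end{thebibliography}

\end{document}
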